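# The global minimizers of Euler's elastica problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the curves of least bending energy with prescribed length, endpoints and end tangents, in every dimension. In the plane we find the cut time of every elastica and the exact number of minimizers for all boundary data. For unequal end tangents the minimizer is unique, except on one real-analytic surface of data, where there are exactly two. The proof rests on a hidden convexity of the minimal energy. In dimension $n\ge3$ the minimizer is always unique up to isometries fixing the data. A nonplanar elastica is minimizing exactly until its chord and end tangents first become coplanar.

## 1. Introduction

Euler's problem is to minimize $\int_0^L|\gamma''|^2ds$ among unit-speed curves in $\mathbb R^n$ with prescribed $\gamma(0),\gamma(L),\gamma'(0),\gamma'(L)$. The critical points are the *elasticae*. The *cut time* of an elastica is the supremum of the $t$ for which its restriction to $[0,t]$ is a minimizer. We assume $|\gamma(L)-\gamma(0)|<L$, since otherwise at most a straight segment is admissible.

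### Previous results

In the plane, Sachkov [1, 2] described the Maxwell points produced by reflections. He obtained an explicit upper bound $\mathbf t$ for the cut time, and proved that there are no conjugate points before $\mathbf t$. Sachkov and Sachkova [3] showed that, for data off two exceptional surfaces, exactly two elasticae satisfy this bound. They left open which of the two is the minimizer, but solved several special families of data.

Ardentov [4] studied the exceptional surfaces, largely numerically, and found data with three and four minimizers. In [5] he computed numerically a "hidden Maxwell stratum", where two elasticae unrelated by symmetry tie, and noted that the optimal synthesis remained open.

Miura and Wheeler [7] proved that planar elasticae with nonconstant monotone curvature are unique minimizers. Together with [6], this gives uniqueness for nearly straightened rods with generic end angles. In space, closed elasticae are understood [11], and some necessary conditions are known for open ones [8]. Miura [9] calls the structure of the set of data with a unique minimizer "a major open problem in elastica theory", "even in the planar case".

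### The planar theorem

Scale the length to $2$. A *rod* is a tangent angle $\theta\in H^1(-1,1)$, taken modulo additive constants. Put
$$J=\frac14\int_{-1}^1\theta'^2,\qquad \alpha=\frac{\theta(1)-\theta(-1)}2,\qquad \sigma=\frac{\theta(1)+\theta(-1)}2,$$
$$Z=\frac12\int_{-1}^1e^{i\theta},\qquad z=x+iy=e^{-i\sigma}Z .$$
Thus $2\alpha$ is the total turning, and $z$ is half the chord, measured from the bisector of the end tangents. We write $\ell=|z|<1$ and $\varphi=|\arg z|\in[0,\pi]$.

Up to rigid motions, boundary data are pairs $(\alpha,z)$ modulo $(\alpha,z)\sim(\alpha+\pi,-z)$. Each has one representative with $0\le\alpha<\pi$. Let $W(\alpha,z)$ be the least value of $J$ among rods with exactly these $\alpha$ and $z$. We call the rods attaining it *$W$-minimizers*. Set
$$D(\alpha,z)=W(\alpha,z)-W(\pi-\alpha,-z),\qquad 0\le\alpha\le\pi .$$

After a rotation, every non-straight elastica is $\theta(s)=\pm\beta(s+\tau)$, where
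$$\beta''=-r\sin\beta,\qquad \beta(0)=0,\qquad \beta'(0)>0,\qquad r\ge0 .$$
We call these rods the *arcs of $\beta$*. Define
$$X(s)=\int_0^s\cos\beta,\qquad g(s)=\int_0^sX\sin\beta,$$
and let $p\in(0,\infty]$ be the first positive zero of $g\sin\beta$. Differentiation shows that
$$rg=\sin\beta-X\beta'. \tag{1}$$
The number $2p$ is Sachkov's bound $\mathbf t$. An arc is *short* if $p>1$ and *critical* if $p=1$.

Let $K(m),E(m)$ be the complete elliptic integrals with parameter $m$. For $0\le\ell<1$, put $A(\ell)=2\arcsin\sqrt m$, where $m$ is the unique solution of $2E/K-1=\ell$.

**Theorem 1 (the plane).**

**(a) Unequal end tangents.** *Let $0<\alpha<\pi$. If $D(\alpha,z)\neq0$, Euler's problem has exactly one minimizer. Its total turning is $2\alpha$ if $D<0$ and $2\alpha-2\pi$ if $D>0$. If $D=0$, there are exactly two minimizers, one with each turning. Each minimizer is the unique short arc with its boundary data and turning.*

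*The set $\Sigma=\{0<\alpha<\pi,\ D=0\}$ is a connected, embedded, real-analytic surface. More precisely, there is $\xi(\alpha)\in(-1,1)$, with the sign of $\pi/2-\alpha$, such that:*

- *on the disc $\ell\le|\xi(\alpha)|$, the function $D$ vanishes at $z=\xi(\alpha)$ and has the sign of $\xi(\alpha)$ elsewhere;*
- *for each $\ell>|\xi(\alpha)|$ there is $\Phi(\alpha,\ell)\in(0,\pi)$ such that $D$ has the sign of $\varphi-\Phi(\alpha,\ell)$.*

**(b) Equal end tangents.** *Let $\alpha=0$. There are $\ell_*\in(0,1)$ and, for $\ell>\ell_*$, angles $\Phi_0(\ell)\in(A(\ell),\pi)$ such that the numbers of minimizers are as follows.*

| $\ell$ | $\varphi$ | turning $0$ | turning $\pm2\pi$ | total |
|---|---|---|---|---|
| $\ell<\ell_*$ | any | 0 | 2 | 2 |
| $\ell=\ell_*$ | $\varphi<A$ | 2 | 2 | 4 |
| $\ell=\ell_*$ | $\varphi=A$ | 1 | 2 | 3 |
| $\ell=\ell_*$ | $\varphi>A$ | 0 | 2 | 2 |
| $\ell>\ell_*$ | $\varphi<A$ | 2 | 0 | 2 |
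| $\ell>\ell_*$ | $A\le\varphi<\Phi_0$ | 1 | 0 | 1 |
| $\ell>\ell_*$ | $\varphi=\Phi_0$ | 1 | 2 | 3 |
| $\ell>\ell_*$ | $\varphi>\Phi_0$ | 0 | 2 | 2 |

**(c) Cut time.** *Let $(\alpha_t,z_t)$ be the data of the initial piece of length $t$ of a non-straight elastica, rescaled to length $2$. The cut time is the first $t\in(0,2p)$ with $(|\alpha_t|,z_t)\in\Sigma$. If there is no such $t$, it is $2p$. For an inflectional elastica with $\max\beta=2\arcsin\sqrt m$, the cut time equals $2p$ if and only if $2E/K-1\ge\ell_*$.*

The surface $\Sigma$ is the hidden Maxwell stratum. The quantities $\xi,\Phi,\Phi_0,\ell_*$ are not given in closed form. Each is the unique root of a strictly monotone function specified in the proof.

### Higher dimensions

The tangent $T=\gamma'$ of a non-straight elastica in $\mathbb R^n$ satisfies
$$T''+\mu T=\lambda,\qquad \mu=|T'|^2+\lambda\cdot T, \tag{2}$$
for a constant vector $\lambda$. Let $t_*$ be the first $t>0$ for which
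$$(v''+\mu v)'=0,\qquad v(0)=v(t)=\int_0^tv=0 \tag{3}$$
has a nonzero scalar solution. Put $t_*=\infty$ if there is no such $t$.

**Theorem 2 (dimension $n\ge3$).**

1. *The restriction of the elastica to $[0,L]$ is a minimizer if and only if $L\le t_*$. For a nonplanar elastica, $t_*$ is the first $t>0$ at which $T(0)$, $T(t)$ and $\gamma(t)-\gamma(0)$ are linearly dependent.*
2. *Any two minimizers with the same data differ by an isometry fixing the data. In particular, the minimizer is unique if the chord and the two end tangents are linearly independent.*
3. *A local minimizer in $H^2$ that lies in a hyperplane is a global minimizer. For $n\ge4$, every local minimizer is global.*
4. *For fixed $L$, the minimal energy is a convex function of the Gram matrix of the chord and the end tangents. It does not depend on $n\ge3$.*

So, for data spanning a plane in $\mathbb R^3$, take a planar minimizer from Theorem 1. If it satisfies $L\le t_*$, it is the unique minimizer in space. Otherwise there are exactly two minimizers, and they are nonplanar mirror images.

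### Hidden convexity

Theorem 1 rests on the following result.

**Theorem 3.** *Let $|\alpha|\le\pi$.*

1. *The $W$-minimizers are exactly the short and critical arcs. A short arc is the only $W$-minimizer with its data.*
2. *We have $W(\alpha,z)=\mathcal W(\cos\alpha,\operatorname{Re}z,|z|^2)$, where $\mathcal W(c,x,\nu)$ is convex on $\{|c|\le1,\ x^2\le\nu<1\}$.*

For generic data, the uniqueness of the short arc is also contained in [3]. Our proof is independent of it.

### Standard facts and sources of ideas

Minimizers exist and are analytic elasticae [1, 10]. The same proof, by the direct method and the multiplier rule, applies to $W$-minimizers. The constraints are a submersion at every non-straight curve, so $W$ is upper semicontinuous. It is lower semicontinuous by weak compactness, hence continuous.

By analyticity, *two minimizers of one problem that agree on an interval coincide*. We use this for cut-and-paste arguments, as in [1, 8].

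The relations (4) below are a form of the sine-Gordon Bäcklund transformation. Such relations appear in integrable defects [13] and in the bicycle correspondence [14]. Lemma 7 uses Born's change of variable [12]. Identities like (10) are familiar from uniqueness proofs for harmonic maps and Ginzburg–Landau minimizers [15].

## 2. A family of sharp inequalities

Let $\theta$ solve $\theta''=-r\sin\theta$ on $\mathbb R$. Regard the quantities $J,\alpha,\sigma,Z,z$ of $s\mapsto\theta(s+\tau)$ as functions of $\tau$, and denote $d/d\tau$ by a dot.

**Lemma 4 (sliding).** *Let $\eta\in\mathbb R$. If*
$$\dot\sigma=\eta\sin\alpha,\qquad \eta\dot\alpha=-r\sin\sigma \tag{4}$$
*hold for one $\tau$, they hold for all $\tau$. The following quantities are then independent of $\tau$:*
$$J+\eta\cos\alpha,\qquad x-\tfrac\eta2|z|^2,\qquad e^{i\sigma}-\eta Z .$$

*Proof.* The equation gives $\ddot\alpha=-r\sin\alpha\cos\sigma$ and $\ddot\sigma=-r\cos\alpha\sin\sigma$. Hence $P=\dot\sigma-\eta\sin\alpha$ and $R=\eta\dot\alpha+r\sin\sigma$ solve the linear system
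$$\dot P=-R\cos\alpha,\qquad \dot R=rP\cos\sigma .$$
This proves the first claim. The second follows from (4) and
$$\dot J=\dot\alpha\dot\sigma,\qquad \dot Z=ie^{i\sigma}\sin\alpha,\qquad \dot x=y\dot\sigma,\qquad \tfrac{d}{d\tau}\tfrac12|z|^2=y\sin\alpha.\qquad\square$$

If $\theta=\beta$ and $\sin\beta(1)\ne0$, then (4) holds at $\tau=0$ with
$$\eta=\beta'(1)/\sin\beta(1). \tag{5}$$

We also record a consequence of (1). If $\beta'>0$ on $[0,1]$, then $(g/\beta')'=\sin^2\beta/\beta'^2$, so
$$\frac{g(1)}{\beta'(1)}=\int_0^1\frac{\sin^2\beta}{\beta'^2}. \tag{6}$$

**Proposition 5.** *Suppose $p>1$. Define $\eta$ by (5), and put $b=\sin\beta(1)/g(1)>0$. Then every arc of $\beta$ minimizes*
$$G=J+\eta\cos\alpha+b\left(x-\tfrac\eta2|z|^2\right)$$
*among all rods, with no constraint. Moreover, a minimizer of $G$ is determined by its $(\alpha,z)$.*

*Proof.* **Step 1: first variation.** The minimum of $G$ is attained, by the direct method. Let $\theta$ be a minimizer, and put $F=b(e^{i\sigma}-\eta Z)$. The variation of the last term of $G$ is $by\,\delta\sigma+\operatorname{Re}(\bar F\,\delta Z)$. Therefore
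$$\theta''=-\operatorname{Im}(\bar Fe^{i\theta}),\qquad \frac{\theta'(1)+\theta'(-1)}2=\eta\sin\alpha,\qquad \frac{\theta'(1)-\theta'(-1)}2=-by .$$
If we normalize $\sigma=0$, then $(\alpha,z)$ determines $F$, $\theta(-1)$ and $\theta'(-1)$. Hence it determines $\theta$.

**Step 2: the minimum is attained at an odd function.** This is clear if $\theta$ is constant. Otherwise rotate so that $F=\tilde r\ge0$, and extend $\theta$ to a solution of $\theta''=-\tilde r\sin\theta$ on $\mathbb R$.

The boundary conditions say that $\dot\sigma=\eta\sin\alpha$ and $\dot\alpha=-by$ at $\tau=0$. The imaginary part of $e^{-i\sigma}F=b(1-\eta z)$ gives $\tilde r\sin\sigma=b\eta y$. So (4) holds with $\tilde r$ in place of $r$, and all translates of $\theta$ have the same value of $G$.

A nonconstant pendulum solution takes a value in $2\pi\mathbb Z$ at some $\tau$. Then $\theta(\cdot+\tau)-\theta(\tau)$ is an odd minimizer.

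**Step 3: odd functions.** Let $\vartheta$ be odd. On $(0,1]$ put
$$\delta=\cos\vartheta-\cos\beta,\qquad q=\beta'/\sin\beta .$$
From $q'=-r-q^2\cos\beta$ we get
$$\tfrac12(\vartheta'^2-\beta'^2)+r\delta+(q\delta)'=\tfrac12(\vartheta'-q\sin\vartheta)^2+\tfrac12q^2\delta^2 .$$
As $s\to0$ we have $q=O(1/s)$ and $\delta=o(s)$. Also $q(1)=\eta$, and $b(1-\eta X(1))=r$ by (1). For odd rods, $z=\int_0^1\cos\vartheta$. Integration therefore gives
$$2\big(G(\vartheta)-G(\beta)\big)=\int_0^1(\vartheta'-q\sin\vartheta)^2+\int_0^1q^2\delta^2-b\eta\Big(\int_0^1\delta\Big)^2 .$$

If $\eta\le0$, the right side is nonnegative. If $\eta>0$, then $\beta'>0$ on $[0,1]$, because $\beta$ is concave there. By (6), $1/(b\eta)=\int_0^1q^{-2}$, so the right side is nonnegative by Cauchy–Schwarz.

Thus $\beta$ minimizes $G$. So do all its arcs, by Lemma 4 and the symmetry $\theta\mapsto-\theta$. $\square$

## 3. Prescribed turning

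### The critical arcs

There are three types.

**Type I: $\beta(1)=\pi$.** Then $\beta$ is strictly increasing and $\beta(s+2)=\beta(s)+2\pi$. All its arcs have $|\alpha|=\pi$.

**Type II: $\beta(1)=0$.** Then $\beta$ has least period $2$, and $-\beta$ is a translate of $\beta$. All its arcs have the same energy, and
$$\alpha=0,\qquad z=X(1)e^{-i\beta(\tau+1)} .$$
Write $\max\beta=2\arcsin\sqrt m$. The standard formula is $X(1)=2E/K-1$. By (1), $rg(1)=X(1)\beta'(0)$, so $X(1)\ge0$.

Conversely, suppose $\beta$ has least period $2$ and $X(1)\ge0$. Then $g(0)=0$ and $g(1)\ge0$. At a critical point of $g$ in $(0,1)$ we have $X=0$, so $rg=\sin\beta>0$ there. Hence $g>0$ on $(0,1)$, and $p=1$.

It follows that each $\ell\in[0,1)$ comes from exactly one such $\beta$. For $\ell>0$, the number of type II arcs with data $(0,z)$ is two, one or zero according as $\varphi<A(\ell)$, $\varphi=A(\ell)$ or $\varphi>A(\ell)$.

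**Type III: $0<\beta(1)<\pi$ and $g(1)=0$.** Identity (6) excludes $\beta'(1)>0$, and (1) excludes $\beta'(1)=0$. So $\beta'(1)<0$, $r>0$, and $\beta$ oscillates. With $\eta<0$ given by (5), identity (1) reads $1-\eta X(1)=0$. By Lemma 4, every arc of $\beta$ has
$$z=1/\eta=X(1)<0 .$$

### Proof of Theorem 3

On rods with given $(\alpha,z)$, the functionals $G$ and $J$ differ by a constant. By Proposition 5, a short arc is therefore the unique $W$-minimizer with its data. A critical arc is a $C^1$ limit of its rescaled proper subarcs, which are short. Since $W$ is continuous, it is also a $W$-minimizer.

Conversely, suppose a $W$-minimizer $\theta$ with $|\alpha|\le\pi$ has $p<1$. Its restrictions to windows $[\tau-p,\tau+p]\subset(-1,1)$ are rescaled critical arcs.

- In type I, $\theta$ is strictly monotone and turns by $2\pi$ in absolute value on the window. This contradicts $|\alpha|\le\pi$.
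- In type II, choose $\tau$ with $\theta'(\tau)\ne0$. Replace $\theta(s)$ on the window by $\theta(2\tau-s)$.
- In type III, choose $\tau$ with $\theta''(\tau)\neq0$. Replace $\theta(s)$ on the window by $\theta(\tau-p)+\theta(\tau+p)-\theta(2\tau-s)$. The chord is unchanged because the window has real $z$.

In the last two cases we get a different $W$-minimizer that agrees with $\theta$ on an interval. This is impossible, and part 1 follows.

The maps $\theta(s)\mapsto\theta(-s)$ and $\theta(s)\mapsto-\theta(-s)$ preserve $J$. They send $(\alpha,z)$ to $(-\alpha,z)$ and $(\alpha,\bar z)$ respectively, so $\mathcal W$ is well defined. For each $\beta$ with $p>1$, Proposition 5 gives
$$\mathcal W(c,x,\nu)\ge G(\beta)-\eta c-bx+\tfrac12b\eta\nu , \tag{7}$$
with equality at the data of all arcs of $\beta$.

No critical arc has $|c|<1$ and $x^2<\nu$. So $\mathcal W$ has a supporting affine function at every interior point of its domain. Being continuous, it is convex. $\square$

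Since $b>0$, inequality (7) has the following consequence.

**Monotonicity.** *Fix $\alpha\in[0,\pi]$ and $\ell>0$. If the $W$-minimizers are short for $\varphi$ in an open subinterval of $[0,\pi]$, then $W(\alpha,\ell e^{i\varphi})$ is strictly increasing on its closure.*

For $0<\alpha<\pi$ this applies to all of $[0,\pi]$.

## 4. Symmetric rods and full turns

For $0\le\alpha\le\pi$ and $|x|<1$, let
$$S(\alpha,x)=\min\Big\{\tfrac12\int_0^1\vartheta'^2:\ \vartheta(0)=0,\ \vartheta(1)=\alpha,\ \int_0^1\cos\vartheta=x\Big\}.$$
This is the least energy among odd rods, so $W\le S$. If the $W$-minimizer at $(\alpha,x)$ is unique, it is odd by symmetry, and $W=S$ there.

Replacing $\vartheta$ by $\arccos\cos\vartheta$, we may assume $0\le\vartheta\le\pi$. Put $x_\alpha=\sin\alpha/\alpha$, with $x_0=1$.

**Lemma 6.**

1. *$S(\alpha,\cdot)$ is convex. It is strictly decreasing for $x\le x_\alpha$ and strictly increasing for $x\ge x_\alpha$. Also $S(0,x)\to0$ as $x\to1$.*
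2. *If $0<\alpha<\pi$ and $x\ge x_\alpha$, then $S(\alpha,x)<S(\pi-\alpha,-x)$.*
3. *If $0\le\alpha<\pi/2$, then $S(\alpha,0)>S(\pi-\alpha,0)$.*

*Proof.* (1) Given $\vartheta_0,\vartheta_1$, define $\vartheta\in[0,\pi]$ by $\cos\vartheta=(1-t)\cos\vartheta_0+t\cos\vartheta_1$. Then $\cos(\vartheta/2)$ is the Euclidean norm of
$$\big(\sqrt{1-t}\,\cos(\vartheta_0/2),\ \sqrt t\,\cos(\vartheta_1/2)\big),$$
and likewise for the sine. Hence $\vartheta\in H^1$ and $\vartheta'^2\le(1-t)\vartheta_0'^2+t\vartheta_1'^2$. This gives convexity.

Without the integral constraint, the unique minimizer is $\vartheta=\alpha s$. So $x_\alpha$ is the unique minimum point, and the remaining claims follow. For $\alpha=0$ we include the endpoint $x=1$, where $S=0$.

(2) Let $\vartheta$ realize $S(\pi-\alpha,-x)$. Then $\omega=\pi-\vartheta$ runs from $\pi$ to $\alpha$ and has mean cosine $x>0$. Its minimum $\omega_0=\omega(s_0)$ is therefore less than $\pi/2$.

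On $[0,s_0]$, replace $\omega$ by $\omega_0(\pi-\omega)/(\pi-\omega_0)$. The new function runs from $0$ to $\alpha$, has smaller energy, and has mean cosine $x'\ge x$. By part 1, $S(\alpha,x)\le S(\alpha,x')<S(\pi-\alpha,-x)$.

(3) Let $\vartheta$ realize $S(\alpha,0)$. It takes the value $\pi/2$. After the last time it does so, replace it by $\pi-\vartheta$. The energy is unchanged and the mean cosine becomes some $x'<0$. So $S(\alpha,0)\ge S(\pi-\alpha,x')>S(\pi-\alpha,0)$. $\square$

For $0<\alpha<\pi$, consider $S(\alpha,x)-S(\pi-\alpha,-x)$. It is positive for $x\le-x_{\pi-\alpha}$, negative for $x\ge x_\alpha$, and strictly decreasing in between. Define $\xi(\alpha)\in(-x_{\pi-\alpha},x_\alpha)$ to be its unique zero. Then
$$\operatorname{sgn}\big(S(\alpha,x)-S(\pi-\alpha,-x)\big)=\operatorname{sgn}(\xi(\alpha)-x). \tag{8}$$
Clearly $\xi(\pi-\alpha)=-\xi(\alpha)$. By part 3, $\xi(\alpha)$ has the sign of $\pi/2-\alpha$.

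**Lemma 7.** *At $(\pi,z)$ there is exactly one $W$-minimizer. Its energy is $w(\ell):=S(\pi,\ell)$, which is strictly increasing in $\ell\in[0,1)$.*

*Proof.* An elastica that turns by $2\pi$ has $\theta'>0$. Use $\theta\in[-\pi,\pi]$ as parameter, and put $\rho=ds/d\theta$. Then $J=\frac14\int d\theta/\rho$ is strictly convex in $\rho$, while the length and chord constraints are linear. This gives uniqueness.

Extend any rod with $\alpha=\pi$ by $\theta(s+2)=\theta(s)+2\pi$. Translation preserves $J$ and $Z$, while $\sigma$ takes every real value. Hence $W(\pi,z)=W(\pi,\ell)=S(\pi,\ell)$. Finally, apply Lemma 6(1) with $x_\pi=0$. $\square$

## 5. Arcs of type III never solve Euler's problem

**Lemma 8.** *An arc of type III with data $(\alpha,x)$ satisfies $J>W(\pi-|\alpha|,-x)$.*

*Proof.* **Reduction to two arcs.** Put $\alpha_0=\beta(1)$. At an extremum of the periodic function $\alpha(\tau)$, relation (4) and $|\sigma|<\pi$ give $\sigma=0$. The two ends then have opposite angles and equal curvatures. By uniqueness for the pendulum equation, the arc is odd, so it is $\pm\beta$. Thus $|\alpha|\le\alpha_0$ for all arcs of $\beta$.

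Along these arcs $x$ is constant, and $J$ is an affine function of $\cos\alpha$ by Lemma 4. By Theorem 3, $J-\mathcal W(-\cos\alpha,-x,x^2)$ is concave in $\cos\alpha$. So it suffices to treat one arc with $\alpha=0$, and the arc $\beta$ itself.

**The case $\alpha=0$.** Take the arc centred at a maximum of $\beta$, and normalize $\theta(\pm1)=0$. The half-period of $\beta$ exceeds $1$, so $\theta\ge0$. Since $z$ is real, $\int\sin\theta=0$. Hence $\theta(s_1)=\pi$ for some $s_1$.

Replace $\theta$ by $2\pi-\theta$ on $[s_1,1]$. The new rod has $\alpha=\pi$ and the same $J$ and $\operatorname{Re}Z$. It is not analytic, so it is not a $W$-minimizer. Lemma 7 gives $J>w(|x|)=W(\pi,-x)$.

**The case $\alpha=\alpha_0$.** Here $J=S(\alpha_0,x)$. Put $a=\pi-\alpha_0$. It suffices to show that $J>S(a,|x|)$.

If $\alpha_0\le\pi/2$, this follows from (8), because $x<0\le\xi(\alpha_0)$. If $|x|\ge x_a$, it follows from Lemma 6(2). Assume therefore that $a<\pi/2$ and $|x|<x_a$. We prove below that
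$$2J|x|>M(a):=(\pi-a)(2-\sin a). \tag{9}$$

Granting this, put $\rho=\min\{|x|/(2-\sin a),\ 1/\alpha_0\}$. Let $\vartheta$ rise from $0$ to $\pi/2$ with slope $1/\rho$, stay there for time $1-\rho\alpha_0$, and fall to $a$ with slope $-1/\rho$. Its mean cosine is $\rho(2-\sin a)\le|x|$, and its energy is $\alpha_0/(2\rho)$.

This energy is less than $J$, by (9) and the Cauchy–Schwarz bound $2J>\alpha_0^2$. Lemma 6(1) now gives $S(a,|x|)<J$.

**Proof of (9).** Rescale so that $r=1$. The interval $[0,1]$ becomes $[0,h]$. Write $\max\beta=2\arcsin\sqrt m$. Then $\beta$ increases on $[0,K]$ and decreases to $\alpha_0>\pi/2$ on $[K,h]$, where $h<2K$. Put
$$e=\int_0^h\beta'^2,\qquad d=-X(h)>0,\qquad c=\cos a .$$
Then $2J|x|=ed$. The standard quarter-period formulas give
$$e\ge e_0(m):=4\big(E-(1-m)K\big),\qquad -X(K)=j(m):=K-2E .$$
Both $e_0$ and $j$ increase with $m$. Moreover $j(m)>0$. Otherwise the converse statement under type II would give $g>0$ on $(0,2K)$, whereas $g(h)=0$.

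Since $g(h)=0$, we have $d\,|\beta'(h)|=\sin a$. Conservation of energy gives $\beta'(h)^2=2(2m-1-c)$. Thus $c<2m-1$, and
$$d^2=\frac{1-c^2}{2(2m-1-c)}\ \ge\ \cos^2\frac a2 . \tag{A}$$
The middle expression increases with $c$ and decreases with $m$.

On $[K,h]$ we have $\sin\beta\le\sin a$ and $-\cos\beta\ge c$. The first bound gives $|\beta'(h)|\le(h-K)\sin a$, that is, $h-K\ge1/d$. The second then gives $d\ge j+c/d$, or
$$d\ge\tfrac12\big(j+\sqrt{j^2+4c}\big). \tag{B}$$

We use the following values [16, Table 17.1], rounded to five decimals.

| $m$ | $K$ | $E$ | consequences |
|---|---|---|---|
| 0.82 | 2.30523 | 1.16480 | $e_0>2.99,\ j<0$ |
| 0.90 | 2.57809 | 1.10477 | $e_0>3.38$ |
| 0.95 | 2.90834 | 1.06047 | $e_0>3.66,\ j>0.78$ |
| 0.98 | 3.35414 | 1.02859 | $e_0>3.84,\ j>1.29$ |

In particular $m>0.82$ and $e>2.99$. The function $M(a)-2.99\cos(a/2)$ is convex on $[0,\pi/2]$. It is negative at $a=\arccos0.6$ and at $a=\pi/2$. By (A), this proves (9) when $c\le0.6$.

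Since $M$ increases with $c$, and $c<2m-1$, the next table covers all remaining cases.

| $m$ | $c$ | $e>$ | $d>$ | by | $M<$ |
|---|---|---|---|---|---|
| [0.82, 0.90] | [0.60, 0.80] | 2.99 | 1.26 | (A) | 3.50 |
| [0.90, 0.95] | [0.60, 0.78] | 3.38 | 1.03 | (A) | 3.39 |
| [0.90, 0.95] | [0.78, 0.90] | 3.38 | 1.27 | (A) | 4.21 |
| [0.95, 0.98] | [0.60, 0.90] | 3.66 | 1.25 | (B) | 4.21 |
| [0.95, 0.98] | [0.90, 0.96] | 3.66 | 1.41 | (B) | 4.92 |
| [0.98, 1) | [0.60, 1) | 3.84 | 1.65 | (B) | 6.29 |

In every row $ed>M$. $\square$

## 6. Proof of Theorem 1

A minimizer of Euler's problem has total turning at most $2\pi$ in absolute value. Otherwise $\theta$ changes by exactly $\pm2\pi$ on a proper subinterval. Running the tangent $e^{i\theta}$ backwards on that subinterval gives a different minimizer that agrees with the first on an interval, which is impossible.

### Part (a)

Only the classes $(\alpha,z)$ and $(\alpha-\pi,-z)$ compete. Their least energies differ by $D(\alpha,z)$.

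A minimizer is not of type I or II, because of its turning. It is not of type III, by Lemma 8. By Theorem 3 it is short, and it is the only minimizer and the only short arc in its class. This proves the count.

For real $z=x$, it follows that every minimizer is odd. So a class contains a minimizer exactly when its value of $S$ is at most that of the other class. By (8),
$$\operatorname{sgn}D(\alpha,x)=\operatorname{sgn}(\xi(\alpha)-x).$$
By the monotonicity in Section 3, for $\ell>0$ the function
$$D(\alpha,\ell e^{i\varphi})=W(\alpha,\ell e^{i\varphi})-W(\pi-\alpha,\ell e^{i(\pi-\varphi)})$$
is strictly increasing in $\varphi\in[0,\pi]$. Its signs at $\varphi=0$ and $\varphi=\pi$ are those of $\xi-\ell$ and $\xi+\ell$. This gives the stated sign pattern and defines $\Phi$.

The roots $\xi$ and $\Phi$ are continuous, because $D$ is continuous and changes sign there. As $\ell\downarrow|\xi|$, the points $\ell e^{\pm i\Phi}$ tend to $\xi$. Hence $\Sigma$ is connected.

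It remains to prove analyticity. A short arc has no conjugate points ([2]; see also [3, §4]). So the analytic map from the initial curvature and the multiplier to $(\alpha,z)$ is locally invertible there. Shortness is an open condition, so the nearby elasticae are $W$-minimizers. Hence $W$ is analytic near the data of a short arc, and $D$ is analytic near $\Sigma$.

At a nonreal point of $\Sigma$, inequality (7) gives $\partial_\varphi W=b\ell\sin\varphi>0$ in each class, so $\partial_\varphi D>0$. Near a real point of $\Sigma$ we have $W=S$ on the real axis in each class. There $\partial_xD<0$, by Lemma 6(1) and $-x_{\pi-\alpha}<\xi<x_\alpha$. So $\Sigma$ is a regular level set.

### Part (b)

The competing turnings are $0$ and $\pm2\pi$. By Lemma 7, each of the last two has exactly one $W$-minimizer, of energy $w(\ell)$.

The type II arcs with $|z|=\ell$ are $W$-minimizers, and one of them is odd. So their common energy is $u(\ell):=S(0,\ell)$. By Lemmas 6 and 7, $u-w$ is strictly decreasing, positive at $0$, and negative near $1$. Let $\ell_*$ be its zero.

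The case $\ell=0$ follows from $u(0)>w(0)$. For $\ell>0$, the $W$-minimizers at $(0,z)$ are as follows.

- **$\varphi\le A(\ell)$.** A type II arc is a $W$-minimizer, so by Theorem 3 none is short. None is of type III, since $\varphi\neq\pi$. Thus there are two if $\varphi<A$ and one if $\varphi=A$, and $W(0,z)=u(\ell)$.
- **$A(\ell)<\varphi<\pi$.** No critical arc has these data. The $W$-minimizer is short and unique. So $W$ is strictly increasing in $\varphi\in[A,\pi]$.
- **$\varphi=\pi$.** If $\theta$ is a $W$-minimizer, then $-\theta$ is a different one. So $\theta$ is not short. It is not of type II, so it is of type III. Lemma 8 gives $W(0,-\ell)>w(\ell)$.

For $\ell>\ell_*$, there is therefore a unique $\Phi_0\in(A,\pi)$ with $W(0,\ell e^{i\Phi_0})=w(\ell)$. Comparing $W(0,z)$ with $w(\ell)$ gives the table.

### Part (c)

Pieces with $t>2p$ are not minimizers, by Theorem 3 and the bound on the turning. For $t\le2p$ we have $|\alpha_t|\le\pi$, and the piece is a $W$-minimizer. So it solves Euler's problem if and only if $D(|\alpha_t|,z_t)\le0$.

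As $t\to0$, the rescaled energy tends to $0$, while the competing energy is at least $(\pi-|\alpha_t|)^2/2$. Thus $D<0$ until its first zero. At that zero there is a second minimizer, so by cut-and-paste no longer piece is minimizing.

If this first zero occurs before $2p$, the arc is short, so $|\alpha_t|<\pi$. When $\alpha_t\neq0$, the data lie on the surface $\Sigma$ of part (a). When $\alpha_t=0$, they lie on the curve $\{\alpha=0,\ \ell>\ell_*,\ \varphi=\Phi_0\}$ of part (b). This curve is an edge of $\Sigma$, because $D$ is continuous and changes sign across it. In statement (c), $\Sigma$ is understood to include this edge. Equivalently,
$$t_{\rm cut}=\min\big\{2p,\ \inf\{t\in(0,2p):D(|\alpha_t|,z_t)=0\}\big\}.$$

Finally, a critical inflectional arc is of type III if $2E/K-1<0$, and is then not a minimizer. Otherwise it is of type II with $\ell=2E/K-1$. It is then a minimizer exactly when $u(\ell)\le w(\ell)$, that is, when $\ell\ge\ell_*$. $\square$

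## 7. Proof of Theorem 2

We minimize $B(T)=\int_0^L|T'|^2$ over $T\in H^1([0,L];S^{n-1})$, with the three vectors $T(0)$, $T(L)$ and $\int T$ prescribed. Let $T$ be a nonconstant solution of (2). Define
$$Q_t(v)=\int_0^t(v'^2-\mu v^2)\qquad\text{on}\qquad\mathcal H_t=\Big\{v\in H_0^1(0,t):\int_0^tv=0\Big\}.$$

**Step 1: if $Q_L\ge0$, then $T$ is a minimizer.** Let $U$ have the same data, and put $V=U-T$. The components $V_k$ lie in $\mathcal H_L$, and $2T\cdot V=-|V|^2$. Integrating by parts and using (2),
$$B(U)-B(T)=\int_0^L\big(|V'|^2+2(\mu T-\lambda)\cdot V\big)=\sum_kQ_L(V_k). \tag{10}$$

**Step 2: a local minimizer in a hyperplane has $Q_L\ge0$.** Near $T$ the admissible maps form a smooth Hilbert manifold. Indeed, the map $V\mapsto\int V$ on $\{V\in H^1_0:V\perp T\}$ is onto. Otherwise some nonzero vector would be parallel to every $T(s)$, and $T$ would be constant.

Let $N$ be a unit normal to the hyperplane, and let $v\in\mathcal H_L$. Then $vN$ is a tangent vector to this manifold. So there are admissible maps $U_\varepsilon=T+\varepsilon vN+o(\varepsilon)$ in $H^1$. By (10),
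$$0\le B(U_\varepsilon)-B(T)=\varepsilon^2Q_L(v)+o(\varepsilon^2).$$

By (2), $T$ stays in the span of $T(0),T'(0),\lambda$. Thus every elastica lies in a three-dimensional affine subspace. Steps 1 and 2 now prove part 3.

**Step 3: independence of dimension.** The tangent of a minimizer lies in a three-dimensional subspace containing the three data vectors. So the minimal energy depends only on their Gram matrix, and not on $n\ge3$.

In particular, a minimizer in $\mathbb R^n$ is a minimizer in $\mathbb R^{n+1}$, where it lies in a hyperplane. Hence *$T$ is a minimizer if and only if $Q_L\ge0$*.

Now let $T_0,T_1$ be minimizers for two sets of data. The map $(\sqrt{1-t}\,T_0,\sqrt t\,T_1)$ takes values in $S^{2n-1}$. Its Gram matrix and its energy are the corresponding convex combinations. This proves part 4.

**Step 4: the cut time.** Let
$$\Lambda(t)=\min\Big\{Q_t(v):v\in\mathcal H_t,\ \int_0^t v^2=1\Big\}.$$
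This function is continuous, nonincreasing, and positive for small $t$. If $\Lambda(t)=0$, a minimizing $v$ satisfies $v''+\mu v=\text{const}$, so it solves (3). Conversely, a solution of (3) has $Q_t(v)=0$. Thus $t_*$ is the first zero of $\Lambda$.

For $t>t_*$ we have $\Lambda(t)<0$. Otherwise the extension by zero of a minimizing $v$ for $t_*$ would be minimizing for $t$. It would then solve the equation in (3) and vanish on an interval, which is impossible. So $Q_L\ge0$ exactly when $L\le t_*$.

If the elastica is nonplanar, $T$ spans a three-dimensional space. By (2), the functions $N\cdot T$, with $N$ in that space, solve $(v''+\mu v)'=0$. By dimension they are all its solutions. So (3) has a nonzero solution exactly when some $N\ne0$ in that space is orthogonal to $T(0)$, $T(t)$ and $\int_0^tT$. This proves part 1.

**Step 5: uniqueness.** Let $T$ and $U$ be minimizers with the same data. By (10), each component of $U-T$ lies in the kernel of $Q_L\ge0$. Hence
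$$U''+\mu U=\tilde\lambda$$
for a constant vector $\tilde\lambda$, with the same function $\mu$ as for $T$.

Taking inner products with $U$ and $U'$ shows that $\mu=|U'|^2+\tilde\lambda\cdot U$, and that $\frac12|U'|^2-\tilde\lambda\cdot U$ is constant. So $\mu-\frac32|U'|^2$ is constant. The same holds for $T$. Since $B(U)=B(T)$, we get $|U'|=|T'|$ everywhere.

Consequently $\lambda\cdot T=\tilde\lambda\cdot U$. Calling this function $f$, we also have
$$\lambda\cdot T'=f'=\tilde\lambda\cdot U',\qquad |\lambda|^2=f''+\mu f=|\tilde\lambda|^2 .$$
So the triples $(T(0),T'(0),\lambda)$ and $(U(0),U'(0),\tilde\lambda)$ have the same Gram matrix. Some orthogonal map $O$ sends the first to the second. By uniqueness for the linear equation, $U=OT$. Since $U$ and $T$ have the same data, $O$ fixes the three data vectors.

If these vectors are independent, they span the space in which $T$ lies, and so $U=T$. This proves part 2. $\square$
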